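\documentclass[12pt]{llncs}

\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\vol}{vol}

\title{The 2-Opt Heuristic Takes an Almost Linear Number of Steps on Random Euclidean Instances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
In experiments on geometric instances of the Traveling Salesman Problem, the 2-Opt heuristic stops after roughly linearly many steps. For $n$ random cities in the unit square and an arbitrary start tour, the best proven bound has been $O(n^{4+1/3}\log n)$. We prove that the expected number of steps is $n^{1+o(1)}$ under both best improvement and random improvement, in every fixed dimension. The exponent is tight. For best improvement, the bound extends to Gaussian perturbations of arbitrary instances and to 3-Opt. With neighbor lists, a 2-optimal tour of a random instance is found in total time $n^{1+o(1)}$. We also show that no almost linear bound holds for all pivot rules.
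\end{abstract}

{\small\textbf{keywords:} traveling salesman problem; Euclidean TSP; 2-Opt; local search; average-case analysis; smoothed analysis}

\section{Introduction}

The Traveling Salesman Problem (TSP) asks for a shortest closed tour through $n$ given cities. Its most basic local search algorithm is the \emph{2-Opt heuristic}. In each \emph{step}, this algorithm shortens the current tour by exchanging two of its edges. It ends with a \emph{2-optimal} tour, which admits no such exchange. A \emph{pivot rule} decides which of the improving exchanges is made. \emph{Best improvement} takes one that saves the most, and \emph{random improvement} takes one uniformly at random.

In the worst case the heuristic is poor. Hougardy, Zaiser, and Zhong~\cite{HZZ} showed that its approximation ratio for the metric TSP is exactly $\sqrt{n/2}$. It can take exponentially many steps in the Euclidean plane~\cite{ERV}, and for general distances this can happen under every pivot rule~\cite{HHH}. In practice, it finds good tours after a number of steps that is close to linear in $n$~\cite{Ben,JM}. The standard setting in which to explain this behavior is that of random cities in the unit cube. There the expected approximation ratio is known to be constant~\cite{CKT}, but the bounds on the number of steps have remained far from the observations.

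In 1989, Kern~\cite{Kern} proved that $O(n^{16})$ steps suffice in the unit square with high probability. In 1999, Chandra, Karloff, and Tovey~\cite{CKT} bounded the expected number of steps by $O(n^{10}\log n)$. Englert, R\"oglin, and V\"ocking~\cite{ERV}, in work first published in 2007, obtained $O(n^{4+1/3}\log n)$ in every fixed dimension $d\ge 2$, and $O(n^{4+1/3-1/d}\log^2 n)$ for start tours built by an insertion heuristic. Gaussian perturbations of arbitrary instances were analyzed further by K\"unnemann, Manthey, and Veenstra~\cite{KMV} and by Manthey and van Rhijn~\cite{MvR}. In the plane the factor $n^{4+1/3}$ remained. All these bounds rest on the smallest possible saving of a step or of a pair of steps. The authors of~\cite{KMV} suggest that a different approach is needed to explain the linear behavior. Our main result determines the correct exponent:

\begin{theorem}\label{thm:main}
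Fix $d\ge 2$ and choose $n$ cities independently and uniformly from $[0,1]^d$. Let the start tour be arbitrary; it may depend on the cities. Under best improvement, and also under random improvement, the expected number of steps of the 2-Opt heuristic is at most
\[ n\cdot e^{O(\sqrt{\log n\,\log\log n})} ~=~ n^{1+o(1)}. \]
The exponent $1$ is tight.
\end{theorem}

For best improvement, the result also holds in the sense of smoothed analysis, and for larger neighborhoods.

\begin{theorem}\label{thm:smoothed}
Fix $d\ge2$. Perturb $n$ arbitrary points of $[0,1]^d$ by adding independent Gaussian noise of standard deviation $\sigma\in(0,1]$ to each coordinate. Under best improvement and from an arbitrary start tour, the 2-Opt and the 3-Opt heuristic take at most $n^{1+o(1)}\sigma^{-O(1)}$ steps in expectation.
\end{theorem}

Practical implementations start from a short tour and only try to connect a city to one of its nearest neighbors~\cite{JM}. We prove the almost linear bound for this version too, and show that with high probability lists of polylogarithmic size leave no improving exchange behind. This gives a bound on the total running time.

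\begin{theorem}\label{thm:time}
For the instances of Theorem~\ref{thm:main}, the 2-Opt heuristic with neighbor lists can be implemented in expected time $n^{1+o(1)}$ such that its output is 2-optimal with probability $1-o(1)$. Here arithmetic operations and square roots have unit cost.
\end{theorem}

The earlier bounds hold for all pivot rules at once. An almost linear bound cannot, because a random planar instance admits runs with $\Omega((n/\log n)^{3/2})$ steps. We do not settle the case of first improvement with a fixed scanning order, nor the model of~\cite{ERV} in which the densities of the cities are only bounded from above.

The proof does not try to exclude steps with a tiny saving. It charges them to other steps. After fixing notation in Section~\ref{sec:notation}, we show in Section~\ref{sec:long} that a tour with even one long edge admits a substantial improvement. In Section~\ref{sec:small}, we show that the tiny improvements among short edges fall into small classes. Each class is soon exhausted unless another step disturbs it. Sections~\ref{sec:best} to~\ref{sec:lists} derive the upper bounds from these two facts, and Section~\ref{sec:lower} contains the lower bounds.

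\section{Random Euclidean TSP and the 2-Opt Heuristic}
\label{sec:notation}

We fix integers $d,k\ge 2$ and assume that $n$ is large in terms of $d$ and $k$. The letter $C$ denotes a positive constant that depends only on $d$ and $k$ and may change between occurrences. Logarithms are natural unless a base is given. We put
\[ h:=e^{\sqrt{\log n\,\log\log n}}, \qquad\text{so that}\qquad \log n\le h=n^{o(1)}. \]

The cities lie in $Q:=[0,1]^d$. We write $|xy|$ for the Euclidean distance of $x$ and $y$, and $c(T)$ for the length of a tour $T$. When convenient, we orient $T$ and call $a$ the \emph{tail} and $b$ the \emph{head} of its edge $(a,b)$. Two edges $(a,b)$ and $(x,y)$ with four distinct endpoints define a \emph{2-change}. It removes these edges and adds the edge $\{a,x\}$ between the tails and the edge $\{b,y\}$ between the heads. Its \emph{gain} is the decrease in tour length,
\[ |ab|+|xy|-|ax|-|by|, \]
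and it is \emph{improving} if the gain is positive. Both orientations of $T$ give the same 2-changes.\medskip

\framebox{\parbox{10.5cm}{
\noindent
{\bfseries 2-Opt heuristic} (start tour $T$, pivot rule)\\[2mm]
1~ \texttt{while} $T$ admits a 2-change of positive gain\\
2~ ~~~~ apply the one selected by the pivot rule\\
3~ \texttt{return} $T$}}\medskip

Random improvement is the same as scanning the 2-changes in a fresh random order and applying the first improving one.

A \emph{connected $k$-change} turns a tour into another one by replacing at most $k$ edges, such that the symmetric difference of the two tours is a connected graph. The sequential exchanges of Lin and Kernighan~\cite{LK} are of this kind. Each component of a symmetric difference of tours contains at least two removed edges. Hence every move of the 2-Opt or the 3-Opt heuristic is connected.

We treat uniform and Gaussian instances together. Let the cities be independent with densities $f_1,\dots,f_n$ on $Q$, and let $\mu:=f_1+\dots+f_n$. For $\phi\ge1$, we call the random instance \emph{$\phi$-regular} if for all $x,y\in Q$
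\[ \mu(x)\le\phi n \qquad\text{and}\qquad \mu(x)\le\phi\,\mu(y)\ \text{ whenever } |xy|\le 1/\phi. \]
The uniform instance has $\mu=n$ and is $1$-regular. By independence, for every measurable $U\subseteq Q^j$ we have
\begin{equation}\label{eq:moment}
\E\big[\#\{j\text{-tuples of distinct cities in }U\}\big]\le\int_U\mu(x_1)\cdots\mu(x_j)\,dx_1\cdots dx_j.
\end{equation}

Edge lengths will be compared with the local spacing of the cities. Given a parameter $\Lambda\ge1$, let
\[ s(x):=\min\{\mu(x)^{-1/d},\,1/(\phi\Lambda)\}, \]
and call $x$ \emph{dense} if $s(x)=\mu(x)^{-1/d}$. An edge is \emph{long} if it has a dense endpoint $x$ such that its length exceeds $\Lambda s(x)$. Otherwise it is \emph{short}. Except in Section~\ref{sec:small}, where $\Lambda$ is arbitrary, we use the values
\[ \lambda:=\phi\log n,\qquad \Lambda:=\lambda^{8d+9},\qquad \gamma:=n^{-1/d}/\Lambda. \]
In the uniform instance all points are then dense, and an edge is long if and only if its length exceeds $R:=\Lambda n^{-1/d}$.

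\section{The Gain Offered by a Long Edge}
\label{sec:long}

For a tour $T$, let $L(t)$ be the number of its edges that are longer than $t$. Let $N(t)$ be the number of its 2-changes with gain at least $t$. The bounds on the approximation ratio in~\cite{CKT} and~\cite{HZZ} use that two edges of a 2-optimal tour cannot be similar. We start with a counting version of the Euclidean argument from~\cite{CKT}.

\begin{lemma}\label{lem:packing}
Let $T$ be an oriented tour in $Q$ and let $0<t\le\sqrt d$.
\begin{enumerate}
\item[(a)] $L(t)^2\le C\,t^{-d}\,(N(t)+L(t))$.
\item[(b)] At most $C\,(N(t)+L(t))$ pairs of edges longer than $t$ have their tails, or their heads, within distance $12t$ of each other.
\item[(c)] If more than $C$ edges longer than $t$ have their tails in one ball of radius $t$, then two of them define a 2-change with gain at least $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
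Cover $Q$ by a grid of $O(t^{-d})$ cubes of diameter $t/4$, and partition the unit sphere into $O(1)$ sets of diameter at most $1/2$. Group the edges longer than $t$ by the cube containing the tail and the set containing the direction.

Let $(x,y)$ and $(x',y')$ be two edges in one group, with lengths $p\le q$. Their endpoints are distinct because $|xx'|<p$. Moreover $|yy'|\le|xx'|+p/2+(q-p)$. So their 2-change has gain at least $3p/2-2|xx'|\ge t$. This gives (c), as a ball of radius $t$ meets $O(1)$ cubes.

It also shows that the group sizes $m_i$ satisfy $\sum_i m_i^2\le 2N(t)+L(t)$. Now (a) follows from the Cauchy--Schwarz inequality. Each cube is within distance $12t$ of $O(1)$ cubes, and $m_im_j\le m_i^2+m_j^2$. This gives (b) for tails. For heads, reverse the orientation.
\hfill\qed
\end{proof}

Lemma~\ref{lem:packing} still allows a 2-optimal tour to contain some very long edges. For random cities this does not happen. Long edges in \emph{shortest} tours were bounded by Rhee and Talagrand~\cite{RT} in 1992. D'Achille, Mattesini, and Trevisan~\cite{DMT} recently treated shortest tours under the costs $|xy|^p$ with $p>1$, by exchanging a long edge with edges near its midpoint. We use an exchange of the same kind, but need a statement about all tours.

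\begin{theorem}\label{thm:long}
A $\phi$-regular instance has the following property with probability at least $1-e^{-\lambda^2/2}$. Let $T$ be any tour with an edge $\{a,b\}$ such that $a$ is dense and $|ab|>r:=\Lambda s(a)$. Then $T$ admits a 2-change with gain at least $\gamma$. This 2-change adds an edge of length at most $r$ whose endpoints are within distance $r$ of $a$.
\end{theorem}

\begin{proof}
Condition on the positions $a$ and $b$ of two cities, with $a$ dense and $|ab|>r$. Put
\[ s:=s(a),\quad u:=\frac{b-a}{|ab|},\quad z:=a+\frac r2\,u,\quad \rho:=\lambda^2s,\quad \tau:=\lambda^{-8d-6}. \]
Then $\rho/r=\tau/\lambda$ and $r\le1/\phi$. In particular, $s^{-d}/\phi\le\mu\le\phi s^{-d}$ at all points of $Q$ within distance $9\rho$ of $z$.

Let $B$ be the ball of radius $\rho$ around $z$. As $z\in Q$ and $\rho\le 1/2$, at least a fraction $2^{-d}$ of $B$ lies in $Q$. The expected number of other cities in $B$ is therefore at least $2^{-d}\vol(B)s^{-d}/\phi-2\ge\lambda^3/C$. By the Chernoff bound, $B$ contains at least $3\lambda^2$ cities, except with probability at most $e^{-\lambda^2}$.

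Call a pair $(x,y)$ \emph{backward} if
\[ x\in B,\qquad |xy|\le8\rho,\qquad |xy|+\langle y-x,u\rangle\le\tau\rho. \]
Such a pair contains neither $a$ nor $b$. The component of $y-x$ orthogonal to $u$ has squared length
\[ (|xy|-\langle y-x,u\rangle)\,(|xy|+\langle y-x,u\rangle)\le16\tau\rho^2. \]
So for given $x$, the point $y$ lies in a cylinder of volume at most $C\rho^d\sqrt\tau$. The integral of $\mu(x)\mu(y)$ over all backward pairs is thus at most $C\phi^2\lambda^{4d}\sqrt\tau\le C/\lambda$. By~\eqref{eq:moment}, the probability that there are $\lceil\lambda^2\rceil$ disjoint backward pairs of cities is at most $(C/\lambda)^{\lceil\lambda^2\rceil}\le e^{-\lambda^2}$.

We exclude both exceptional events for all choices of the two cities. This costs probability at most $2n^2e^{-\lambda^2}\le e^{-\lambda^2/2}$. The rest of the argument is deterministic.

Orient $T$ such that $(a,b)$ is an edge, and consider the edges with tail in $B$. Suppose that more than $C$ of them are longer than $8\rho$. Then Lemma~\ref{lem:packing}(c) gives a 2-change with gain at least $8\rho$ that adds an edge inside $B$.

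Otherwise, at least $3\lambda^2-C$ of them have length at most $8\rho$. These edges form disjoint paths, so we can select $\lceil\lambda^2\rceil$ disjoint ones. One of the selected edges, say $(x,y)$, is not backward. Every point $p$ within distance $9\rho$ of $z$ satisfies $\langle p-a,u\rangle\ge r/4$ and $\langle b-p,u\rangle\ge r/4$. From $\sqrt{\alpha^2+\beta^2}\le\alpha+\beta^2/(2\alpha)$ we get
\[ |ax|\le\langle x-a,u\rangle+162\rho^2/r,\qquad |by|\le\langle b-y,u\rangle+162\rho^2/r. \]
Hence the 2-change defined by $(a,b)$ and $(x,y)$ has gain at least
\[ |xy|+\langle y-x,u\rangle-324\rho^2/r~\ge~\tau\rho\,(1-324/\lambda)~\ge~\tau\rho/2. \]
It adds the edge $\{a,x\}$, of length at most $r/2+\rho\le r$.

In both cases the gain is at least $\tau\rho/2=\lambda^{-8d-4}s/2$. This is at least $\gamma$, because $s\ge(\phi n)^{-1/d}$.
\hfill\qed
\end{proof}

\section{The Number of Steps with Small Gain}
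\label{sec:small}

Englert, R\"oglin, and V\"ocking~\cite{ERV} used that two steps which share an edge are unlikely to both have a small gain. We consider whole connected families of such steps and bound how long a family can stay active. Percolation arguments of a related kind are used for the zero-temperature dynamics of spin systems~\cite{NNS}. The following theorem holds for every pivot rule.

\begin{theorem}\label{thm:small}
Consider a $\phi$-regular instance and any $\Lambda\ge1$. There is a random variable $A$, determined by the cities, with $\E[A^2]\le(\phi\Lambda h)^C$ and the following property. Every sequence of improving connected $k$-changes has at most
\[ A\cdot\big(n+n^{1/d}c(T_0)+Z\big) \]
steps, where $T_0$ is its start tour and $Z$ is the number of its steps that remove a long edge.
\end{theorem}

We need a bound on the probability of a small gain that does not depend on the shape of the change. The use of the Cauchy--Schwarz inequality below is a known device for sublevel set estimates, see Carbery, Christ, and Wright~\cite{CCW}.

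\begin{lemma}\label{lem:smallball}
Let $u$ and $v$ be independent uniform points in a ball of radius $\rho$ in $\mathbb{R}^d$. For all measurable real functions $f,g$ and all $\varepsilon>0$,
\[ \Pr\Big[\,\big|\,|uv|+f(u)+g(v)\,\big|\le\varepsilon\rho\,\Big]\le C\varepsilon^{1/16}. \]
\end{lemma}

\begin{proof}
We may assume $\rho=1$ and $\varepsilon\le1$. Let $p$ be the probability in question, and let $u',v'$ be two further independent uniform points. By two applications of the Cauchy--Schwarz inequality, the event holds for all four pairs $(u,v)$, $(u',v)$, $(u,v')$, $(u',v')$ with probability at least $p^4$. In the alternating sum $f$ and $g$ cancel, so in this case
\begin{equation}\label{eq:four}
\big|\,|uv|-|u'v|-|uv'|+|u'v'|\,\big|\le4\varepsilon.
\end{equation}
The probability that $|uu'|<\sqrt\varepsilon$ or $|uv|<\sqrt\varepsilon$ is at most $2\varepsilon$. Fix $u,u',v'$ with $D:=|uu'|\ge\sqrt\varepsilon$. Let $v$ range over the sphere of radius $t\in[\sqrt\varepsilon,2]$ around $u$, and let $\theta\in[0,\pi]$ be the angle between $v-u$ and $u'-u$. Then \eqref{eq:four} confines $|u'v|$ to an interval of length $8\varepsilon$. We have $|u'v|^2=t^2+D^2-2tD\cos\theta$ and $|u'v|\le t+D$. So $\cos\theta$ is confined to an interval of length $8\varepsilon(1/t+1/D)\le16\sqrt\varepsilon$, and $\theta$ to an interval of length $C\varepsilon^{1/4}$. For $d\ge2$ this describes a fraction of at most $C\varepsilon^{1/4}$ of the sphere. Integrating over $t$ gives $p^4\le C\varepsilon^{1/4}$.
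\hfill\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:small}]
An \emph{exchange} is a connected simple graph on at most $2k$ cities in which each edge is marked as removed or added. Its gain is the length of the removed edges minus the length of the added edges. An exchange does not refer to any tour, but every connected $k$-change defines one. We call an exchange \emph{$\varepsilon$-small} if all its edges are short and its gain lies in $(0,\varepsilon n^{-1/d}]$.

Let $m:=\lceil\sqrt{\log n/\log\log n}\,\rceil$. Then $n^{1/m}\le h$ and $m^m\le h^C$. An \emph{$\varepsilon$-chain} consists of a city $v_0$ and $\varepsilon$-small exchanges $M_1,\dots,M_m$ with the following property. Put $W_0:=\{v_0\}$ and $W_i:=W_{i-1}\cup V(M_i)$. Then each $M_i$ has a vertex in $W_{i-1}$, and it has an edge with both endpoints outside $W_{i-1}$.

\medskip\noindent\emph{Chains are unlikely.}
Every short edge $\{x,y\}$ satisfies
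\begin{equation}\label{eq:short}
|xy|\le\sqrt d\,\phi\Lambda s(x)\qquad\text{and}\qquad 1/\phi\le s(y)/s(x)\le\phi.
\end{equation}
The first bound holds by definition if $x$ is dense, and otherwise $\phi\Lambda s(x)=1$. For the second, note that $s(x)=s(y)$ if neither point is dense. If one of them is dense, then $|xy|\le1/\phi$ and regularity applies.

Let an $\varepsilon$-small exchange have a vertex at $x$. By~\eqref{eq:short}, each of its vertices $y$ lies in the ball $B_x$ around $x$ of radius
\[ 2k\sqrt d\,\phi^{2k+1}\Lambda s(x)~\ge~n^{-1/d}, \]
and satisfies $\mu(y)\le s(y)^{-d}\le\phi^{2kd}s(x)^{-d}\le(2\phi\Lambda)^C/\vol(B_x)$.

Number the at most $1+2km$ cities of a chain in order of first appearance. Each $M_i$ is a marked graph on at most $2k$ of these numbers. So there are at most $(2m)^{Cm}$ combinatorial types of chains. Fix a type and apply~\eqref{eq:moment}. We integrate first over the new vertices of $M_m$, then over those of $M_{m-1}$, and so on.

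When we treat $M_i$, the positions of $W_{i-1}$ are fixed. Let $x$ be the position of a vertex of $M_i$ in $W_{i-1}$. At the cost of a factor $(2\phi\Lambda)^C$, we may replace the new vertices by independent uniform points of $B_x$. Two of them, $u$ and $v$, are joined by an edge. Once all others are fixed, the gain of $M_i$ has the form $\pm(|uv|+f(u)+g(v))$. By Lemma~\ref{lem:smallball}, the integral for $M_i$ is at most $(2\phi\Lambda)^C\varepsilon^{1/16}$. The final integral over $v_0$ contributes a factor $n$. Hence
\[ \Pr[\text{an $\varepsilon$-chain exists}]\le n\big((2m\phi\Lambda)^C\varepsilon^{1/16}\big)^m\le(H\varepsilon)^{m/16} \]
for some $H=(\phi\Lambda h)^C$.

From now on let $\varepsilon:=2^{-J}/H$, where $J\ge0$ is the least integer for which no $(2^{-J}/H)$-chain exists. Such an integer exists because there are finitely many exchanges. As $m\ge48$ for large $n$, we have $\Pr[J>j]\le8^{-j}$ for all $j\ge 0$. Therefore
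\begin{equation}\label{eq:eps}
\E[\varepsilon^{-2}]\le H^2\Big(1+\sum_{j\ge0}4^{j+1}8^{-j}\Big)=9H^2.
\end{equation}

\medskip\noindent\emph{Classes have small vertex covers.}
Call two $\varepsilon$-small exchanges adjacent if they share an edge, regardless of its marks. A \emph{class} is a connected component under this relation. Different classes use disjoint sets of edges. We claim that the set $F$ of edges used by a class has a vertex cover of size at most $w:=2km$.

Start with $W_0=\{v_0\}$ for a vertex $v_0$ of the class. Suppose that $W_i$ does not cover $F$. Then some exchange of the class has a vertex in $W_i$ and an edge not covered by $W_i$. Indeed, otherwise every exchange of the class that meets $W_i$ is completely covered, so all adjacent exchanges meet $W_i$ too. By connectivity, $W_i$ would then cover $F$. Take such an exchange as $M_{i+1}$ and continue. As there is no $\varepsilon$-chain, we reach a cover $W_i$ with $i<m$. This proves the claim.

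\medskip\noindent\emph{Counting the steps.}
Consider an improving sequence, and let $Y$ be the number of its steps that are not $\varepsilon$-small. At most $n^{1/d}c(T_0)/\varepsilon$ steps have gain above $\varepsilon n^{-1/d}$. At most $n+kZ$ steps add a long edge, since each added edge is later removed or stays in the final tour. Thus
\[ Y\le n^{1/d}c(T_0)/\varepsilon+n+(k+1)Z. \]

For a class with edge set $F$, cut the sequence into \emph{periods} at those of the $Y$ steps that remove or add an edge of $F$. Let $T$ denote the current tour. Within a period, only steps of this class alter $T\cap F$. They preserve the degree of each city in $T\cap F$, and they strictly decrease the length of $T\cap F$. By the claim, $T\cap F$ has at most $2w$ edges. So throughout the period it has a fixed number of edges, on a fixed set of at most $4w$ cities, and it never returns to an earlier value. Hence the period contains at most $(4w)^{4w}\le h^C$ steps of the class.

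The first period of a class can contain a step of that class only if $T_0\cap F\ne\emptyset$. This holds for at most $n$ classes. Each of the $Y$ steps starts a new period for at most $2k$ classes. So the sequence has at most $Y+(n+2kY)h^C$ steps. The theorem follows with $A:=h^C/\varepsilon$ and~\eqref{eq:eps}.
\hfill\qed
\end{proof}

The theorem also lets us ignore unlikely events when we bound expectations.

\begin{corollary}\label{cor:moment}
In a $\phi$-regular instance, let $S^*$ be the largest number of steps in a sequence of improving connected $k$-changes. Then $\E[(S^*)^2]\le(\phi n)^C$. An event of probability at most $e^{-\lambda^2/3}$ contributes at most $1$ to $\E[S^*]$.
\end{corollary}

\begin{proof}
For $\Lambda=2(\phi n)^{1/d}$ no point is dense, so no edge is long. Theorem~\ref{thm:small} gives $S^*\le CAn^2$ and hence the first statement. By the Cauchy--Schwarz inequality, the event contributes at most $(\phi n)^Ce^{-\lambda^2/6}\le1$.
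\hfill\qed
\end{proof}

\section{The Upper Bound for Best Improvement}
\label{sec:best}

The case $\phi=1$ and $k=2$ of the next theorem is the first bound in Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:best}
In a $\phi$-regular instance, start from any tour and repeatedly apply a connected $k$-change of largest gain, as long as this gain is positive. The expected number of steps is at most $n(\phi h)^C$.
\end{theorem}

\begin{proof}
Suppose that a tour $T$ has $N(t_0)=0$ for some $t_0\ge n^{-1/d}$. Lemma~\ref{lem:packing}(a) gives $L(t)\le Ct^{-d}$ for all $t\ge t_0$. So there is a constant $C_1$ with
\[ c(T)=\int_0^\infty L(t)\,dt\le nt_0+Ct_0^{1-d}<C_1nt_0. \]
It follows that every tour with $c(T)\ge C_1n^{1-1/d}$ admits a 2-change with gain at least $c(T)/(C_1n)$. The start tour has length at most $n\sqrt d$. Therefore we reach a tour $T_0$ with $c(T_0)\le C_1n^{1-1/d}$ after $O(n\log n)$ steps.

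By Corollary~\ref{cor:moment}, we may restrict attention to instances with the property of Theorem~\ref{thm:long}. If a step removes a long edge, then a gain of $\gamma$ is available, so the step itself gains at least $\gamma$. From $T_0$ on, this happens at most $c(T_0)/\gamma\le C_1n\Lambda$ times. By Theorem~\ref{thm:small}, there are at most $CAn\Lambda$ steps after $T_0$. Finally, $\Lambda\,\E[A]\le(\phi h)^C$.
\hfill\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:smoothed}]
For an integer $D\ge D_0:=\lceil\log n\rceil$, let $\mathcal E_D$ be the event that all cities lie in $[-D,1+D]^d$. It fails with probability at most $2dne^{-D^2/2}$. Condition on $\mathcal E_D$ and scale this cube to $Q$, which does not affect the algorithm. The cities remain independent. With $\sigma':=\sigma/(2D+1)$, each density is at most $(\sigma')^{-d}$, and its logarithm is Lipschitz on $Q$ with constant $\sqrt d/(\sigma')^2$. So the instance is $\phi$-regular with $\phi=(CD/\sigma)^d$.

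Let $S$ be the number of steps. Theorem~\ref{thm:best}, Corollary~\ref{cor:moment}, and the Cauchy--Schwarz inequality give
\begin{align*}
\E[S]&\le\E[S\mid\mathcal E_{D_0}]+\sum_{D\ge D_0}\Big(\E[S^2\mid\mathcal E_{D+1}]\,(1-\Pr[\mathcal E_D])\Big)^{1/2}\\
&\le n(h/\sigma)^C+\sum_{D\ge D_0}(nD/\sigma)^Ce^{-D^2/4}~\le~n(h/\sigma)^C.
\end{align*}
For $k=2$ and $k=3$ this is the assertion.
\hfill\qed
\end{proof}

\section{The Upper Bound for Random Improvement}
\label{sec:random}

From now on the instance is uniform, so $\phi=1$ and $\Lambda=(\log n)^{8d+9}$. Call the instance \emph{good} if it has the property of Theorem~\ref{thm:long} and
\begin{equation}\label{eq:balls}
\text{for all $t\ge R$, each city has at most $Cnt^d$ cities within distance $t$.}
\end{equation}
To obtain~\eqref{eq:balls}, apply the Chernoff bound to the radii $2^jR$ and note that $nR^d=\Lambda^d$. Thus the instance is good with probability at least $1-e^{-\lambda^2/3}$. By Corollary~\ref{cor:moment}, we may ignore all other instances.

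In a good instance, Theorem~\ref{thm:long} assigns to each long edge of a tour a 2-change with gain at least $\gamma$. One of the four cities of this 2-change is within distance $R$ of an endpoint of the long edge. By~\eqref{eq:balls}, each 2-change is assigned at most $C\Lambda^d$ times. Hence every tour satisfies
\begin{equation}\label{eq:many}
L(R)\le C\Lambda^dN(\gamma).
\end{equation}

A random step may remove a long edge and yet gain very little, so the argument of Section~\ref{sec:best} does not apply. We use a second potential function to show that such steps are rare on average.

\begin{theorem}\label{thm:random}
In the uniform instance, the 2-Opt heuristic with random improvement takes at most $nh^C$ steps in expectation, from any start tour.
\end{theorem}

\begin{proof}
Fix a good instance and a start tour. A step from a tour $T$ belongs to the \emph{first phase} if $c(T)\ge2nR$, and to the \emph{second phase} otherwise. For a 2-change, let $\ell_1\le\ell_2$ be the lengths of the removed edges and $\ell_1'\le\ell_2'$ those of the added edges. Call it a \emph{split} if $\ell_1'\ge6\max\{\ell_1,R\}$. A step is \emph{critical} if it is not a split and, in addition, belongs to the first phase or removes a long edge.

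\medskip\noindent\emph{Splits.}
Consider the potential
\[ \Psi(T):=\sum_{\{x,y\}\in E(T)}\log_2\max\{1,|xy|/R\}~\in~[0,\,n\log_2n]. \]
For a split, the triangle inequality gives $\ell_2\le\ell_1+\ell_1'+\ell_2'\le3\ell_2'$. So a split increases $\Psi$ by
\[ \log_2\frac{\ell_1'\,\ell_2'}{\max\{\ell_1,R\}\max\{\ell_2,R\}}~\ge~\log_2\frac63~=~1. \]
A critical step decreases $\Psi$ by at most $2\log_2n$. Any other step removes no long edge and does not decrease $\Psi$. If the run has $X$ critical steps, it therefore has at most $(n+2X)\log_2n$ splits. Our aim is now to show that $\E[X]\le n\log^Cn$.

Let $t\ge R$. In any tour, the number of 2-changes with $\ell_1>t$ that are not splits is at most
\begin{equation}\label{eq:nonsplit}
C\log n\cdot(N(t)+L(t)).
\end{equation}
Indeed, if $2^jt<\ell_1\le2^{j+1}t$, then $\ell_1'<12\cdot2^jt$. We apply Lemma~\ref{lem:packing}(b) to each of the $O(\log n)$ values $2^jt$ and use that $N$ and $L$ are nonincreasing. If a 2-change with $\ell_1\le t$ is not a split, then it adds an edge shorter than $6t$. Note that at most two 2-changes of a tour add a given edge.

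\medskip\noindent\emph{The first phase.}
Let $T$ be the current tour and $t:=c(T)/(2n)\ge R$. Let $G$ be the sum of the gains of all improving 2-changes of $T$. We have $\int_t^{\sqrt d}L(x)\,dx\ge c(T)-nt=nt$ and $\log(\sqrt d/t)\le\log n$. So some $t'\in[t,\sqrt d]$ satisfies $t'L(t')\ge nt/\log n$. Then $(t')^dL(t')\ge\Lambda^d/\log n$, which tends to infinity. Lemma~\ref{lem:packing}(a) therefore yields $N(t')\ge(t')^dL(t')^2/C$, and so
\[ G~\ge~t'N(t')~\ge~\frac{n^2t^{d+1}}{C\log^2n}. \]
Also $G\ge tN(t)$, and $L(t)\log n\le n\log n\le n^2t^d$. By \eqref{eq:balls} and \eqref{eq:nonsplit}, the number of 2-changes that are not splits is at most
\[ C\log n\cdot(N(t)+L(t))+Cn^2t^d~\le~C\log^2n\cdot G/t. \]
Divide by the number of improving 2-changes. If $g$ denotes the gain of the next step, we obtain
\[ \Pr[\text{the next step is critical}\mid T]~\le~Cn\log^2n\cdot\E[\,g/c(T)\mid T\,]. \]
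As $g/c(T)\le\log c(T)-\log(c(T)-g)$, the values $g/c(T)$ sum to at most $1+\log n$ over the first phase. Here the term $1$ accounts for its last step. So the first phase has at most $Cn\log^3n$ critical steps in expectation.

\medskip\noindent\emph{The second phase.}
A critical 2-change with $\ell_1\le R$ adds an edge shorter than $6R$ at an endpoint of a long edge. By~\eqref{eq:balls}, a tour has at most $C\Lambda^dL(R)$ such 2-changes. Together with \eqref{eq:nonsplit} and \eqref{eq:many}, the number of critical 2-changes is at most
\[ C\log n\cdot(N(R)+L(R))+C\Lambda^dL(R)~\le~C\Lambda^{2d}N(\gamma). \]
So in each step, the probability of a critical 2-change is at most $C\Lambda^{2d}$ times the probability of a gain of at least $\gamma$. Such a gain occurs at most $2nR/\gamma=2n\Lambda^2$ times in the second phase. Altogether $\E[X]\le n\log^Cn$.

Every step of the first phase, and every step that removes a long edge, is a split or critical. For each good instance, there are thus at most $n\log^Cn$ such steps in expectation. Now apply Theorem~\ref{thm:small} to the second phase, whose start tour $T_0$ has $n^{1/d}c(T_0)\le2n\Lambda$. As $A$ is determined by the cities, the expected number of steps for this instance is at most $(1+A)\,n\log^Cn$. Averaging over the cities completes the proof.
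\hfill\qed
\end{proof}

\section{The Upper Bound for Neighbor Lists}
\label{sec:lists}

Let $K:=\lceil\Lambda^{d+1}\rceil$, which is polylogarithmic in $n$. Two cities are \emph{neighbors} if one is among the $K$ nearest cities to the other. Almost surely there are no ties. A 2-change is \emph{local} if at least one of its added edges joins two neighbors. The 2-Opt heuristic \emph{with neighbor lists} uses local 2-changes only.

It is well known that each city $v$ has at most $CK$ neighbors. Indeed, space is covered by $O(1)$ cones at $v$ of angular diameter below $60^\circ$. Among any $K+1$ cities in one cone, the one farthest from $v$ is closer to all the others than to $v$. Hence each edge of a tour is removed by at most $CK$ local 2-changes.

\begin{theorem}\label{thm:lists}
In the uniform instance, let the start tour have length at most $\alpha n^{1-1/d}$, where $\alpha\ge1$. Under best improvement or random improvement, the 2-Opt heuristic with neighbor lists takes at most $\alpha nh^C$ steps in expectation. With probability $1-o(1)$, every tour without an improving local 2-change is 2-optimal.
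\end{theorem}

A tour with $\alpha=O(1)$ is obtained by visiting the cells of a grid with $\Theta(n)$ cells in snake order. Consequently, every insertion heuristic gives $\alpha=O(\log n)$, by its logarithmic approximation ratio~\cite{RSL}.

\begin{proof}
In a good instance, any two cities within distance $R$ are neighbors by~\eqref{eq:balls}. So the 2-changes provided by Theorem~\ref{thm:long} are local, and \eqref{eq:many} remains true if $N(\gamma)$ counts local 2-changes only.

At most $\alpha n\Lambda$ steps gain $\gamma$ or more. Under best improvement, every step that removes a long edge is among them. Now consider random improvement. At most $CKL(R)$ local 2-changes remove a long edge. By~\eqref{eq:many}, the probability of choosing one of these is at most $CK\Lambda^d$ times the probability of a gain of at least $\gamma$. For both rules and each good instance we get $\E[Z]\le\alpha n\log^Cn$. Theorem~\ref{thm:small} gives the bound on the number of steps.

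In a good instance, a tour without an improving local 2-change has no long edge. Any improving 2-change would then add an edge shorter than $R$, and would be local. So the tour is 2-optimal.
\hfill\qed
\end{proof}

It remains to find the steps quickly. The difficulty is that a 2-change reverses a part of the tour. This can turn many distant exchanges, which would have produced two cycles, into valid 2-changes. We handle this with a dynamic minimum spanning forest, in the spirit of dynamic bipartiteness testing~\cite{HK}. Holm, de Lichtenberg, and Thorup~\cite{HLT} showed that a minimum spanning forest of an initially empty graph on $n$ nodes can be maintained deterministically in amortized time $O(\log^4n)$ per insertion or deletion of an edge.

\begin{proof}[of Theorem~\ref{thm:time}]
We start with the snake tour and use best improvement among the local 2-changes. The $K$ nearest cities to all cities can be computed in time $O(Kn\log n)$~\cite{Vai}.

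We maintain an auxiliary graph with $2n$ nodes, namely $(a,b)$ and $(b,a)$ for each edge $\{a,b\}$ of the tour. For each subpath $a,b,b'$ of the tour, in either direction, we link $(a,b)$ and $(b,b')$ with weight $0$. These links form two cycles, one for each orientation of the tour. Next, let $\{a,b\}$ and $\{x,y\}$ be disjoint tour edges such that $a$ and $x$ are neighbors and $g:=|ab|+|xy|-|ax|-|by|>0$. We link $(a,b)$ and $(y,x)$ with weight $1/g$.

Replacing these two edges by $\{a,x\}$ and $\{b,y\}$ gives a tour if and only if $(a,b)$ and $(x,y)$ belong to the same orientation. This means that the link joins the two cycles. So a minimum spanning forest contains a link of positive weight if and only if an improving local 2-change exists. It then contains exactly one, and this link describes a local 2-change of largest gain.

The auxiliary graph is defined without orienting the tour. In a step, we reuse the four nodes of the removed edges for the added edges, and only the $O(K)$ links at these nodes change. So the initialization takes time $n\log^Cn$, and each step takes amortized time $\log^Cn$. Theorem~\ref{thm:lists} completes the proof.
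\hfill\qed
\end{proof}

\section{The Lower Bound on the Number of Steps}
\label{sec:lower}

The first part of the following theorem gives the tightness claimed in Theorem~\ref{thm:main}. The second part shows that some assumption on the pivot rule is necessary.

\begin{theorem}\label{thm:lower}
With probability $1-o(1)$, the uniform instance has
\begin{enumerate}
\item[(a)] a start tour from which the 2-Opt heuristic takes at least $n/4$ steps under every pivot rule, and
\item[(b)] a sequence of $\Omega\big((n/\log n)^{1+1/d}\big)$ improving 2-changes.
\end{enumerate}
\end{theorem}

\begin{proof}
For (a), visit the cities in the order in which they were drawn. The expected number of short edges in this tour is at most $CnR^d=o(n)$. So with probability $1-o(1)$ it has at least $n/2$ long edges. By Theorem~\ref{thm:long}, all of them must be removed, and a step removes at most two.

For (b), let $q:=\lfloor\beta(n/\log n)^{1/d}\rfloor$ with a small constant $\beta>0$. Divide $Q$ into cubes of side $\eta:=1/(3q+1)$. The ball of radius $\eta/10$ around the center of a cube is empty with probability at most $e^{-n\eta^d/C}\le n^{-2}$. So with probability $1-o(1)$ we can select a city in each of these balls.

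The cubes form $(3q+1)^{d-1}$ parallel rows. In each row, number the selected cities consecutively by $1,\dots,3q+1$. The distance of cities $i$ and $j$ differs from $\eta|i-j|$ by at most $\eta/5$. Put $p_i:=2q+1+i$ and form the path
\[ 1,\ p_1,\ 2,\ p_2,\ \dots,\ q,\ p_q,\ q+1,\ q+2,\ \dots,\ 2q+1. \]
Join the paths of all rows and the remaining cities to a tour in any way.

For $p>2q+1\ge i+2$, a 2-change turns the subpath $i,\,p,\,i+1,\,i+2$ into $i,\,i+1,\,p,\,i+2$. Its gain is at least
\[ \eta\,\big((p-i)+1-1-(p-i-2)\big)-4\eta/5~>~0. \]
In this way we move $p_q$ forward $q$ times, then $p_{q-1}$ forward $q$ times, and so on down to $p_1$. This takes $q^2$ steps in each row. In total we obtain $q^2(3q+1)^{d-1}=\Omega((n/\log n)^{1+1/d})$ improving 2-changes.
\hfill\qed
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ben} J.\,L. Bentley. Fast algorithms for geometric traveling salesman problems. \emph{ORSA J. Comput.} 4 (1992), 387--411.

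\bibitem{CCW} A. Carbery, M. Christ, and J. Wright. Multidimensional van der Corput and sublevel set estimates. \emph{J. Amer. Math. Soc.} 12 (1999), 981--1015.

\bibitem{CKT} B. Chandra, H. Karloff, and C. Tovey. New results on the old $k$-opt algorithm for the traveling salesman problem. \emph{SIAM J. Comput.} 28 (1999), 1998--2029.

\bibitem{DMT} M. D'Achille, F. Mattesini, and D. Trevisan. Concentration for random Euclidean combinatorial optimization. arXiv:2602.21851, 2026.

\bibitem{ERV} M. Englert, H. R\"oglin, and B. V\"ocking. Worst case and probabilistic analysis of the 2-Opt algorithm for the TSP. \emph{Algorithmica} 68 (2014), 190--264. Extended abstract in SODA 2007; corrected version arXiv:2302.06889.

\bibitem{HHH} S. Heimann, H.\,P. Hoang, and S. Hougardy. Closing all-exp gaps in local search for the traveling salesman problem and maximum constraint assignment. arXiv:2610.31513, 2026.

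\bibitem{HK} M.\,R. Henzinger and V. King. Randomized fully dynamic graph algorithms with polylogarithmic time per operation. \emph{J. ACM} 46 (1999), 502--516.

\bibitem{HLT} J. Holm, K. de Lichtenberg, and M. Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. \emph{J. ACM} 48 (2001), 723--760.

\bibitem{HZZ} S. Hougardy, F. Zaiser, and X. Zhong. The approximation ratio of the 2-Opt heuristic for the metric traveling salesman problem. arXiv:1909.12025, 2019.

\bibitem{JM} D.\,S. Johnson and L.\,A. McGeoch. The traveling salesman problem: a case study in local optimization. In E.\,H.\,L. Aarts and J.\,K. Lenstra, editors, \emph{Local Search in Combinatorial Optimization}, 215--310. Wiley, 1997.

\bibitem{Kern} W. Kern. A probabilistic analysis of the switching algorithm for the Euclidean TSP. \emph{Math. Programming} 44 (1989), 213--219.

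\bibitem{KMV} M. K\"unnemann, B. Manthey, and R. Veenstra. Smoothed analysis of the 2-Opt heuristic for the TSP under Gaussian noise. arXiv:2308.00306, 2023.

\bibitem{LK} S. Lin and B.\,W. Kernighan. An effective heuristic algorithm for the traveling-salesman problem. \emph{Oper. Res.} 21 (1973), 498--516.

\bibitem{MvR} B. Manthey and J. van Rhijn. Improved smoothed analysis of 2-Opt for the Euclidean TSP. arXiv:2211.16908, 2022.

\bibitem{NNS} S. Nanda, C.\,M. Newman, and D.\,L. Stein. Dynamics of Ising spin systems at zero temperature. In \emph{On Dobrushin's Way: From Probability Theory to Statistical Physics}. Amer. Math. Soc., 2000.

\bibitem{RT} W.\,T. Rhee and M. Talagrand. On the long edges in the shortest tour through $n$ random points. \emph{Combinatorica} 12 (1992), 323--330.

\bibitem{RSL} D.\,J. Rosenkrantz, R.\,E. Stearns, and P.\,M. Lewis. An analysis of several heuristics for the traveling salesman problem. \emph{SIAM J. Comput.} 6 (1977), 563--581.

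\bibitem{Vai} P.\,M. Vaidya. An $O(n\log n)$ algorithm for the all-nearest-neighbors problem. \emph{Discrete Comput. Geom.} 4 (1989), 101--115.

\end{thebibliography}

\end{document}
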